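# Motion of Ising grains under curvature, a weak field and immobile impurities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that grains of the two-dimensional kinetic Ising model, in its low temperature limit, move with the normal velocity $v=M[(\gamma+\gamma'')\kappa+H]$. The initial shape is arbitrary, and the field may vary in space and time and change sign. The result covers the crossover between curvature-driven and field-driven motion, and establishes the weak-field limit conjectured by Lacoin in level-set form. It also holds with a quenched random field that is far stronger, site by site, than the driving force. For a grain of size $L$ and a driving force of order $1/N$, independent centered fields of amplitude $o(N^{-1/2}/\log L)$ leave the motion unchanged. This is optimal up to logarithms: there is an independent centered field of amplitude $N^{-1/2}\log^2L$ that pins the boundary for a superpolynomial time.

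## I. Introduction

A grain boundary responds at once to its curvature, to applied forces and to the impurities in its path. The kinetic Ising model is the simplest lattice system in which all three can be studied together. On the square lattice at low temperature, the expected law of motion is

$$
v=M^*\kappa+MH,\qquad M^*=\frac1{2(|\cos\phi|+|\sin\phi|)^2},\qquad M=\frac{\beta\,|\sin\phi\cos\phi|}{|\cos\phi|+|\sin\phi|}. \tag{1}
$$

Here $\phi$ is the inclination, $\kappa$ the curvature, $H$ the field, and $M^*=M(\gamma+\gamma'')$ the reduced mobility. The coefficients go back to Barma [1] and Spohn [2].

Karma and Lobkovsky [3] derived Eq. (1), which we normalize as in their Appendix A, from the diffusion of kinks. Their derivation applies to a monotone staircase. To describe a closed grain, staircases must be joined at the $\langle10\rangle$ orientations, where kinks annihilate. They also gave a qualitative picture of pinning by strong immobile impurities.

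For a single staircase, Eq. (1) follows from the hydrodynamic limit of the weakly asymmetric exclusion process [4]. For closed grains at $H=0$, Lacoin, Simenhaus and Toninelli proved it first for convex shapes [5] and then for smooth Jordan curves with finitely many inflection points [6]. Dagallier [7] studied large deviations for a modified contour dynamics. Lacoin [8] treated convex grains in a fixed field, where curvature plays no role. He left the crossover $\beta H\sim1/L$, in which both terms of Eq. (1) matter, as a conjecture. For random media there are rigorous pinning results for effective interface models [9] and a physical theory of thermal creep [10]. We know of no earlier scaling limit for an Ising grain in a random field.

Here we prove Eq. (1) for arbitrary bounded grains, throughout the crossover, and in the presence of a quenched random field. We also determine, up to logarithms, how strong an independent random field may be. The motion is unaffected when the squared amplitude of the random part of $\beta H$ is small compared with the driving force, and it can be arrested when the squared amplitude is large.

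Section II A states the main theorem. Sections II B and II C treat short pieces of interface with many and with few kinks, and Sec. II D assembles them into the motion of a grain. Section III concerns pinning, and Sec. IV concludes. The two longer estimates are proved in the appendices.

## II. Two-dimensional kinetic Ising model in a random field

### A. The model and the law of motion

Each site $z\in\mathbb Z^2$ carries a rate-one Poisson clock, defined for all real times. Each ring has an independent mark, uniform in $[0,1]$. At a ring, the spin $\sigma_z$ takes the majority value of its four neighbors. A tie is resolved as $+$ if the mark is at most $(1+\tanh b_z)/2$, where $b_z=\beta H_z$. This is heat-bath dynamics in the limit $\beta J\to\infty$ at fixed $b_z$.

The rule is *monotone*. Two processes that use the same clocks and marks stay ordered in a region if their initial states, boundary spins and fields are ordered.

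We take

$$
b_z(t)=\frac1N\,h_L\Big(\frac zL,\frac t{LN}\Big)+\xi_z , \tag{2}
$$

where $h_L$ converges uniformly to a bounded Lipschitz function $h$. The impurity fields $\xi_z$ are independent of each other and of the clocks, have mean zero, and satisfy $|\xi_z|\le\delta$. They need not be identically distributed. The parameters $N=N_L\le L$ and $\delta=\delta_L$ satisfy

$$
\frac NL\to\nu\in[0,1],\qquad \frac N{\log^2L}\to\infty,\qquad \delta\sqrt N\,\log L\to0 . \tag{3}
$$

The choice $N=L$ is the crossover regime, and it includes zero applied field. The case $\nu=0$ is field-dominated motion.

Grains may split or merge, so we describe them by level sets. For this we use a biased version of the median process [11]. Each site carries a real number $U_t(z)$. At a ring, order the neighboring values as $a_1\le a_2\le a_3\le a_4$. Set $U_t(z)=a_3$ if the mark would resolve a tie as $+$, and $U_t(z)=a_2$ otherwise. For every $\alpha$, the sets $\{U_t>\alpha\}$ and $\{U_t\ge\alpha\}$ then evolve as sets of plus spins.

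Let $u_0$ be continuous on $\mathbb R^2$ and constant outside a rectangle, and put

$$
U_0(z)=u_0(z/L),\qquad u^L(\mathbf r,t)=U_{LNt}(\lfloor L\mathbf r\rfloor).
$$

A site outside a rectangle has at most one neighbor inside it. Hence $U_t$ never changes outside the dilated rectangle.

The level-set form of Eq. (1) is $\partial_tu=F[u]$, where $F[u]=F(\mathbf r,t,\nabla u,D^2u)$ and

$$
F(\mathbf r,t,p,X)=\nu\,\frac{p_2^2X_{11}-2p_1p_2X_{12}+p_1^2X_{22}}{2(|p_1|+|p_2|)^2}+h(\mathbf r,t)\,\frac{|p_1p_2|}{|p_1|+|p_2|}. \tag{4}
$$

Solutions are meant in the viscosity sense [12]. An upper semicontinuous function $v$ is a subsolution if $\partial_t\varphi\le F^*[\varphi]$ at every local maximum of $v-\varphi$ with $t>0$ and $\varphi$ smooth. The upper semicontinuous envelope $F^*$ differs from $F$ only at $p=0$, and it vanishes at $(p,X)=(0,0)$. Supersolutions are defined symmetrically.

The function $F$ is degenerate elliptic and continuous for $p\neq0$. It is bounded by $C(|p|+|X|)$ and Lipschitz in $\mathbf r$ with constant $C|p|$. The comparison theorem of Giga, Goto, Ishii and Sato [13] therefore applies, and we use it in the following form.

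> Let $v$ be a bounded subsolution and $w$ a bounded supersolution, both constant outside a fixed rectangle. If $v\le u_0\le w$ at $t=0$, then $v\le w$.

**Theorem 1.** *Under conditions (3), almost surely, $u^L\to u$ locally uniformly on $\mathbb R^2\times[0,\infty)$. Here $u$ is the unique bounded viscosity solution of $\partial_tu=F[u]$, $u(\cdot,0)=u_0$, that is constant outside a rectangle.*

Systems with different $L$ may be coupled in any way.

To apply the theorem to a grain, let $\mathcal D$ be any bounded set and start with plus spins exactly on $L\mathcal D$. Take $u_0$ to be the signed distance to $\partial\mathcal D$, positive inside and truncated at $-1$. The plus set always lies between $\{U_t>0\}$ and $\{U_t\ge0\}$. For large $L$, all spins are therefore plus on any compact subset of $\{u>0\}$, and minus on any compact subset of $\{u<0\}$. The interface is confined to $\{u=0\}$, which is the standard generalized solution of Eq. (1).

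With $N=L$, constant $h$ and $\xi=0$, this is the limit conjectured in Ref. [8], in level-set form and up to the normalization of the field.

### B. Velocity of a short segment via the dynamics of kinks

By conditions (3), we can fix a sequence $K=K_L$ with

$$
K/\log L\to\infty,\qquad K^2/N\to0,\qquad \delta K\sqrt N\to0 . \tag{5}
$$

We will use Bernstein's inequality for a martingale $\mathcal M$ that starts at $0$, has jumps at most $j$, and has predictable quadratic variation at most $Q$:

$$
\mathbb P(\sup|\mathcal M|\ge a)\le2\exp[-a^2/2(Q+ja)]. \tag{6}
$$

In the rotated coordinates $x=z_1-z_2$, $y=z_1+z_2$, a staircase is a path $\eta$ with steps $\pm1$ that passes between the sites. The spins below it are plus. Only corner spins can flip, and a flip changes $\eta(x)$ by $\pm2$. This is the exclusion-process description of kinks used in Refs. [1,3].

A *block* consists of $2\ell+1$ consecutive columns, labeled $-\ell,\dots,\ell$, with $\eta(\pm\ell)$ held fixed. Let $\lambda$ be the chord joining the two ends and $s$ its slope, and put

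$$
\zeta=\eta-\lambda,\qquad \chi=1-s^2,\qquad D=\ell^2/N .
$$

The equilibrium density of corners is $\chi/2$. We call the block *regular* if

$$
\chi\ge\tfrac12K^{3/4}N^{-1/2},\qquad \tfrac12\le\frac{\ell^3}{\chi KN^2}\le2 . \tag{7}
$$

The displacement $D$ accumulated in one relaxation time then exceeds the thermal roughness $\sqrt{\chi\ell}$ by a factor of order $\sqrt K$.

**Lemma 1.** *Fix $c,h_0\in\mathbb R$, $\tau\in(0,1)$ and $\theta>0$, and put*

$$
T=\tau\ell^2,\qquad q(x)=\frac{c\,(x^2-\ell^2)}{2N},\qquad f=\frac{c+h_0\chi}2 .
$$

*For large $L$, the path in any regular block, evolving in the field $h_0/N+\xi_z$, can be started from a random state independent of the clocks so that, with probability at least $1-L^{-10}$,*

$$
\max_x|\zeta_0(x)-q(x)|\le\theta D,\qquad \sup_{T\le t\le T+1}|\zeta_t(0)-q(0)-\tau fD|\le(\theta+4\tau^2|f|)D .
$$

Thus the segment moves with velocity $f/N$, which is Eq. (1) in rotated coordinates.

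The proof is in Appendix A. The impurity force on a kink may exceed the driving force by a factor of almost $\sqrt N$, so it cannot be bounded term by term. It does, however, derive from a potential. Over the area swept by the segment, that potential typically varies by only $\delta\sqrt{\ell D}=O(\delta\sqrt{KN})\to0$. Reversibility converts this static fact into a bound on the time-integrated force.

### C. Segments near a high symmetry orientation

Near $\langle10\rangle$, the first condition in (7) fails and kinks meet antikinks. We will not need the exact velocity there. It is enough to know that a flat terrace does not erode. We return to the lattice coordinates, now written $(i,j)$.

**Lemma 2.** *Fix $a>0$, and put $m=\lfloor aK^2\rfloor$, $w=\lceil K\sqrt N\rceil$ and $T=w^2/8$. For large $L$, the following holds with probability at least $1-L^{-10}$, simultaneously for all processes driven by the given clocks and the field (2). Suppose that the rectangle $|i|\le2w$, $1\le j\le m$ is minus at time $0$, and that the row just below it is minus at all times before some $t\le T+1$. Then the sites $(0,j)$ with $1\le j\le m/2$ are minus at time $t$.*

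*Proof.* Consider an auxiliary process in which the row below the rectangle is frozen minus and all other outside spins are frozen plus. In addition, any row reduced to one minus spin is erased at once. By monotonicity, its minus set is contained in that of the process in the statement.

Its rows remain nested intervals. Indeed, only the ends of rows can move, and an end can retreat only if the site above it is plus. Thus the column heights $g(i)$ form a unimodal profile with no peak of width one.

Apart from erasures, the drift of $g(i)$ in zero field is

$$
\tfrac12\operatorname{sgn}[g(i+1)-g(i)]-\tfrac12\operatorname{sgn}[g(i)-g(i-1)] .
$$

Let $\psi(i)=(1-|i-w|/w)_+$. The sum $\sum_i\psi(i)g(i)$ starts at $mw$. We bound its possible losses up to time $T+1$.

- The profile has at most $2m$ steps. Summation by parts shows that the zero-field drift is at least $-m/w$, which gives a loss of at most $(1/8+o(1))mw$.
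- At most $4m$ flips are available at any time, and $\sup|b_z|=o(1/w)$ by (5). The field therefore contributes $o(mw)$.
- Each row is erased at most once, so erasures contribute at most $m$.
- The martingale part has jumps at most $1$ and $Q\le4m(T+1)$. By (6), it stays below $mw/8$ except with probability $2e^{-m/100}$.

Hence the sum stays above $mw/2$, and some column with $i>0$ has $g(i)>m/2$. The same holds for some $i<0$. Unimodality gives $g(0)>m/2$. ∎

### D. Evolution of an Ising grain

We now prove Theorem 1. We follow the method of Barles and Souganidis for monotone schemes [14], which was applied to long-range spin systems in Ref. [15]. Comparison with mesoscopic pieces of interface is also used in Ref. [16].

Fix rational parameters in Lemmas 1 and 2, and a bounded region of scaled space and time. There are $O(L^6)$ choices of block or rectangle, integer starting time, lattice orientation and sign of the spins. By the Borel–Cantelli lemma, almost surely all the conclusions hold for all large $L$. We intersect these events over countably many parameters and regions. The rest of the argument is deterministic.

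Extend $u^L$ to $t<0$ by its initial value, and define

$$
\bar u(\mathbf r,t)=\limsup_{L\to\infty,\ (\mathbf r',t')\to(\mathbf r,t)}u^L(\mathbf r',t').
$$

Define $\underline u$ in the same way with $\liminf$.

#### 1. A restricted class of test functions

Let $\Phi(\mathbf r)=r_1^4+r_2^4$. Call a smooth function $\varphi$ *tame* at $(\mathbf r_0,t_0)$ in either of two cases:

- both components of $\nabla\varphi(\mathbf r_0,t_0)$ are nonzero;
- $\varphi=\varphi_0(t)+\varphi_1(r_1)+\varphi_2(r_2)$, where for $i=1,2$ either $\varphi_i'(r_{0,i})\neq0$ or $\varphi_i$ is a positive multiple of $(r_i-r_{0,i})^4$.

Near $(\mathbf r_0,t_0)$, a tame function has $\partial_i^2\varphi=0$ wherever $\partial_i\varphi=0$. Its gradient can vanish only at $\mathbf r=\mathbf r_0$.

**Lemma 3.** *Let $\bar u-\varphi$ have a local maximum on $\mathbb R^2\times[0,\infty)$ at $(\mathbf r_0,t_0)$, where $\varphi$ is tame. Assume that $t_0>0$, or that $t_0=0$ and $\bar u(\mathbf r_0,0)>u_0(\mathbf r_0)$. Then $\partial_t\varphi\le F^*[\varphi]$ at $(\mathbf r_0,t_0)$.*

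*Proof.* Adding $\Phi(\mathbf r-\mathbf r_0)+(t-t_0)^2$ preserves tameness and makes the maximum strict. Normalize so that $\varphi=\bar u=\alpha$ at $(\mathbf r_0,t_0)$. If $t_0=0$, the maximum is also strict with respect to negative times, since $\bar u=u_0$ there.

Suppose that the conclusion fails. Then $\partial_t\varphi>F^*[\varphi]$ on a small closed cylinder $\mathcal Q$ centered at $(\mathbf r_0,t_0)$. Let $\mathcal Q'$ be the concentric cylinder of half the size. For some $\epsilon>0$ and all large $L$, we have $u^L\le\varphi-2\epsilon$ on $\mathcal Q\setminus\mathcal Q'$.

Call a site plus when $u^L>\alpha-\epsilon$. If $t_0>0$, we take $\mathcal Q$ inside $\{t>0\}$. If $t_0=0$, we take $\mathcal Q$ and $\epsilon$ so small that all its sites are minus for $t\le0$. In both cases the spins obey the update rule in the interior of $\mathcal Q$.

Plus sites in $\mathcal Q\setminus\mathcal Q'$ have $\varphi>\alpha+\epsilon$. By the definition of $\bar u$, for infinitely many $L$ there are also plus sites approaching $(\mathbf r_0,t_0)$, where $\varphi<\alpha+\epsilon$. For these $L$, let $t_L$ be the first time at which a plus site $z_L$ in $\mathcal Q$ has $\varphi\le\alpha+\epsilon$.

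Just before $t_L$, either $z_L$ or one of its neighbors was plus. Hence $\varphi=\alpha+\epsilon+O(1/L)$ at the scaled point $(z_L/L,\,t_L/LN)$. Along a subsequence, this point converges to some $(\mathbf r_*,t_*)\in\mathcal Q'$ with $t_*\le t_0$.

We have $\nabla\varphi(\mathbf r_*,t_*)\neq0$. Otherwise $\mathbf r_*=\mathbf r_0$, and then $\partial_t\varphi>0$ along $\mathbf r=\mathbf r_0$ would give $\varphi(\mathbf r_*,t_*)\le\alpha$.

Move the microscopic origin to $(z_L,t_L)$. At earlier times, all nearby plus sites lie on one side of the level surface of $\varphi$ through the origin. We show that this forces $z_L$ to be minus at time $t_L$, which is a contradiction. Let $p$ be the gradient of $\varphi$ at the scaled point, and put

$$
\chi_L=4|p_1p_2|/(|p_1|+|p_2|)^2 .
$$

Passing to a further subsequence, we are in one of two cases.

*Case 1: $\chi_L\ge K^{3/4}N^{-1/2}$.* By a lattice symmetry, assume $p_1,p_2<0$. Take $\ell=\lceil(\chi_LKN^2)^{1/3}\rceil$, so that $1\ll D\ll\ell\ll N$. Expand the level surface in rotated coordinates. For $|x|\le\ell$ and $-\ell^2-1\le t<0$, the nearby plus sites lie below

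$$
y=s_Lx+\frac{c_*x^2}{2N}+\frac{v_*t}N+o(D),\qquad 1-s_L^2=\chi_L . \tag{8}
$$

If $y=Y(x,t)$ is the macroscopic level surface through the limit point, then $c_*=\nu Y_{xx}$ and $v_*=Y_t$ there. Substitution in Eq. (4) shows that $\partial_t\varphi>F[\varphi]$ means

$$
v_*>\tfrac12(c_*+h_*\chi_*),\qquad h_*=h(\mathbf r_*,t_*),\qquad \chi_*=\lim\chi_L .
$$

Choose rationals $c>c_*$ and $h_0>h_*$ such that $f_*=(c+h_0\chi_*)/2$ still satisfies $2v_0:=v_*-f_*>0$. Then choose rationals $\tau\in(0,1)$ and $\theta>0$ with

$$
2|v_*|\tau<c-c_*,\qquad 4\tau|f_*|<v_0,\qquad 3\theta<v_0\tau .
$$

Let

$$
P(x)=s_Lx+cx^2/2N-v_*\tau D+2\theta D,
$$

and consider the block whose end heights are the admissible integers nearest to $P(\pm\ell)$. Its slope is $s_L+O(1/\ell)$ and $\chi_L\ell\to\infty$, so it is regular. Moreover $\lambda+q=P+O(1)$.

Start the path of Lemma 1 at the integer time that precedes $t_L$ by an amount in $[T,T+1)$. Initially the path lies above the curve (8). Its ends stay above that curve, because $(c-c_*)D/2>|v_*|\tau D$. Its field dominates the true field.

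Apply monotonicity in the box $|x|<\ell$, $|y|\le4\ell$. The true spins are minus along the top of the box, and the auxiliary spins are plus along the bottom. So the true plus sites stay below the path up to and including $t_L$. At that time, Lemma 1 gives

$$
\eta(0)\le\big[-2v_0\tau+4\tau^2|f_*|+3\theta+o(1)\big]D<0 .
$$

Hence $z_L$ is minus.

*Case 2: $\chi_L<K^{3/4}N^{-1/2}$.* The limiting gradient is parallel to a lattice axis. By symmetry, assume that it points along $+r_2$. Tameness gives $\partial_1^2\varphi=0$ at the limit point. Hence $F[\varphi]=0$ there, and $v_*:=\partial_t\varphi/\partial_2\varphi>0$.

Take $w$ and $T$ as in Lemma 2. Over $|i|\le2w$, the tilt of the level curve contributes a height $O(\chi_Lw)=O(K^{7/4})$. Its curvature contributes $o(w^2/L)=o(K^2)$. For $-T-1\le t<0$, the nearby plus sites therefore lie above

$$
j=-v_*t/N+o(K^2),
$$

and $T/N\sim K^2/8$.

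Choose a rational $a<v_*/8$. Place the rectangle of Lemma 2 so that $z_L$ lies in its central column and in row $\lfloor m/4\rfloor$. Start at an integer time as in Case 1. The rectangle is initially minus, and the row below it stays minus. Lemma 2 shows that $z_L$ is minus. ∎

#### 2. General test functions

The next step adapts a doubling argument of Barles and Georgelin [17]. It is the reason why the exact velocity at $\langle10\rangle$ was not needed.

Let $\varphi$ be any smooth function such that $\bar u-\varphi$ has a strict local maximum at $(\mathbf r_0,t_0)$, with $t_0>0$. Maximize

$$
\bar u(\mathbf r,t)-\varphi(\mathbf r',t)-\Phi(\mathbf r-\mathbf r')/\epsilon
$$

over a small compact neighborhood of $(\mathbf r_0,\mathbf r_0,t_0)$. The maximizers $(\mathbf r_\epsilon,\mathbf r'_\epsilon,t_\epsilon)$ converge to this point as $\epsilon\to0$. Stationarity in $\mathbf r'$ gives

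$$
p:=\nabla\varphi(\mathbf r'_\epsilon,t_\epsilon)=\nabla\Phi(\mathbf r_\epsilon-\mathbf r'_\epsilon)/\epsilon .
$$

Put $X=D^2\varphi(\mathbf r'_\epsilon,t_\epsilon)$. We claim that

$$
\partial_t\varphi(\mathbf r'_\epsilon,t_\epsilon)\le F^*(\mathbf r_\epsilon,t_\epsilon,p,X). \tag{9}
$$

If $p_1p_2\ne0$, this is Lemma 3 applied to $\varphi(\mathbf r-\mathbf r_\epsilon+\mathbf r'_\epsilon,t)$.

Otherwise, say $p_1=0$, so that $r_{\epsilon,1}=r'_{\epsilon,1}$. The function $\varphi(\mathbf r'_\epsilon,t)+\Phi(\mathbf r-\mathbf r'_\epsilon)/\epsilon$ is tame at $(\mathbf r_\epsilon,t_\epsilon)$, and $F^*$ vanishes on it there. Lemma 3 shows that the left side of (9) is at most $0$. Maximality in $r'_1$ gives $X_{11}\ge0$, so the right side is at least $\nu X_{11}/2\ge0$.

This proves (9). Letting $\epsilon\to0$ shows that $\bar u$ is a subsolution.

#### 3. The initial condition

Suppose that $\bar u(\mathbf r_0,0)>u_0(\mathbf r_0)$. Let $(\mathbf r_\epsilon,t_\epsilon)$ maximize $\bar u-\varphi$ over $t\ge0$, where

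$$
\varphi=\Phi(\mathbf r-\mathbf r_0)/\epsilon+Ct,\qquad C>0 .
$$

This function is tame everywhere. Since $\bar u$ is bounded, $\Phi(\mathbf r_\epsilon-\mathbf r_0)=O(\epsilon)$ uniformly in $C$. For small $\epsilon$ we thus have $\bar u(\mathbf r_\epsilon,t_\epsilon)\ge\bar u(\mathbf r_0,0)>u_0(\mathbf r_\epsilon)$.

Lemma 3 gives $C\le F^*[\varphi]$ at the maximizer. The right side has a bound that depends on $\epsilon$ but not on $C$, which is impossible for large $C$. Hence $\bar u(\cdot,0)\le u_0$.

Reversing all spins and fields shows that $\underline u$ is a supersolution with $\underline u(\cdot,0)\ge u_0$. Comparison gives $\bar u\le\underline u$, so the two functions coincide. Their common value is a continuous solution, which is unique by comparison. Equality of $\bar u$ and $\underline u$ is equivalent to locally uniform convergence. This proves Theorem 1. ∎

## III. Pinning by immobile impurities

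The condition on $\delta$ in (3) cannot be relaxed by more than a power of $\log L$.

**Theorem 2.** *Let $N$ satisfy the first two conditions in (3), and let $h_L\equiv h\ge1$ be constant. Put $\delta=N^{-1/2}\log^2L$, and let $k$ be the multiple of $4$ nearest to $(N/\log L)^{1/3}$. Let the $\xi_z$ be independent fair signs $\pm\delta$ in the band $0<z_1+z_2<k$, and zero elsewhere.*

*Start from a plus grain $L\mathcal D$, where $\mathcal D$ is bounded and contained in $\{r_1+r_2\le0\}$. Almost surely, for all large $L$, the grain remains in $\{z_1+z_2\le2k\log^2L\}$ until time $\exp(\log^2L)$. In particular, the conclusion of Theorem 1 fails for this field.*

The mechanism is the one that localizes a random copolymer [18]. The interface gains free energy by dipping into the band wherever the impurities favor it. To escape, it must give up this gain over a long stretch. The estimate is proved in Appendix B.

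To verify the last assertion, take

$$
u_0=\max(-1,\,1-|\mathbf r-\mathbf r_c|),\qquad \mathbf r_c=-(1,1)/\sqrt2 .
$$

The grain is a unit disk tangent to the line $r_1+r_2=0$ at the origin. There $F[u_0]=h/(2\sqrt2)-\nu/4>0$.

For small $\epsilon>0$, the function $u_0+\epsilon t-|\mathbf r|^4$ is a strict smooth subsolution on a small disk about the origin. By continuity, it stays below $u$ on the boundary of that disk for a short time. The supersolution property then keeps it below $u$ inside, so $u(0,t)>0$ for small $t>0$.

Equation (1) thus carries the grain a macroscopic distance across the line. The actual grain crosses it by at most $2k\log^2L=o(L)$.

## IV. Conclusions

We have proved the full law of motion (1), with curvature and field acting together, for arbitrary bounded grains of the two-dimensional kinetic Ising model in its low temperature limit. The annihilation of kinks at high symmetry orientations enters only through the stability of a flat terrace.

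Independent immobile impurities act only through their mean field as long as $\delta^2\ll1/(N\log^2L)$. A suitable band of impurities pins the boundary at $\delta^2=(\log^4L)/N$. For this class of fields, the threshold is therefore $\delta^2\approx1/N$ up to logarithms.

Several questions are not settled here. We have not closed the logarithmic gap, and our pinning example does not cover disorder that is identically distributed over the whole plane. If the set $\{u=0\}$ develops an interior, Theorem 1 does not determine the spins inside it. Fixed positive temperature and three dimensions are also outside the scope of this work.

## Appendix A: Derivation of the velocity of a segment

We prove Lemma 1. Constants denoted $C$ depend only on $c$ and $h_0$. The symbols $O$ and $o$ may depend on all fixed parameters, but they are uniform over regular blocks. From (5) and (7),

$$
\tfrac12\chi K\ell\le D^2\le2\chi K\ell,\qquad \ell D\le2\chi KN,\qquad K\ll D\ll\chi\ell . \tag{A1}
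$$

The last relation is equivalent to $\ell/N\ll\chi$. By (5), any fixed power of $L$ is eventually smaller than $e^K$.

### 1. Typical paths

Let $\pi$ be the uniform measure on paths in the block. The dynamics is reversible with respect to $\mu=\pi e^V/Z$, where

$$
V=\frac{h_0}N\sum_x\zeta(x)+W,\qquad W=2\sum_z\xi_z\big(\mathbf 1_{z\text{ below }\eta}-\mathbf 1_{z\text{ below }\lambda}\big).
$$

The sums run over the interior columns. With $S=\max|\zeta|$, at most $\ell(S+2)$ sites contribute to $W$.

Fix a large constant $A$ and an integer $n\ge3$, and put $w=\lceil\ell/n\rceil$. Let $I_x$ be the indicator of a corner at $x$. Let $G$ be the set of paths such that

1. $S\le8\sqrt A\,D$, and $|\zeta(x)-\zeta(x')|\le8\sqrt{A/n}\,D$ whenever $|x-x'|\le w$;
2. $\big|\sum_{-\ell<x\le x'}(I_x-\chi/2)\big|\le8\sqrt A\,D$ for all $x'<\ell$;
3. $|W|\le R:=12A\,\delta K\sqrt N$.

Note that $R\to0$ by (5).

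Let $P_s$ be the law of independent steps $\pm1$ with mean $s$. The prescribed endpoint is the most likely one under $P_s$, so $\pi\le(2\ell+1)P_s$. A centered step $\Xi$ has variance $\chi$ and $|\Xi|\le2$. Hence

$$
E_se^{a\Xi}\le e^{\chi a^2}\qquad(|a|\le\tfrac12). \tag{A2}
$$

A sum of at most $m$ such terms therefore exceeds $y\le\chi m$ in absolute value with probability at most $2e^{-y^2/4\chi m}$. The same bound holds for sums of $I_x-\chi/2$ over $x$ of one parity, since these terms are independent.

By (A1), conditions 1 and 2 fail with $\pi$-probability at most $L^Ce^{-AK}$. For a path satisfying condition 1, $W$ has at most $18\sqrt A\,KN$ terms. Hoeffding's inequality then bounds the probability that condition 3 fails by $2e^{-AK}$. Writing $\mathbb E$ for the average over impurities, we obtain

$$
\mathbb E\,\pi(G^c)\le L^Ce^{-AK}.
$$

Since $\delta^2N\to0$, we also have $\mathbb E\,e^{2V}\le\exp[C\ell(S+2)/N]$ for each path. Applying (A2) with $|a|=C\ell/N$ gives

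$$
\mathbb E\,\pi(e^{2V})\le L^C\exp(C\chi\ell^3/N^2)\le e^{CK}.
$$

The Cauchy–Schwarz and Markov inequalities now show that, outside a set of impurity configurations of probability $3e^{-K}$,

$$
Z\le e^{CK},\qquad \pi(e^V\mathbf 1_{G^c})\le e^{(C-A/2)K},\qquad \pi(G^c)\le e^{(C-A)K}. \tag{A3}
$$

From now on we fix impurities satisfying (A3).

### 2. The initial state

Divide the block into $2n$ intervals of length $\lfloor\ell/n\rfloor$ or $\lceil\ell/n\rceil$. Let $E$ be the event that, at each division point, $\zeta$ takes the admissible value nearest to $q$.

On each interval this prescribes a slope $s'$ with $|s'-s|\le(|c|+1)\ell/N\ll\chi$, so $|s'|<1$. The relative entropy of a step of mean $s'$ with respect to a step of mean $s$ is at most $(s'-s)^2/\chi$. The standard lower bound for binomial probabilities therefore gives

$$
\pi(E)\ge P_s(E)\ge(\ell+1)^{-2n}\exp(-C\ell^3/\chi N^2)\ge e^{-CK}.
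$$

On $G$ we have $|V|\le C\sqrt A\,K$. For large $A$, (A3) then yields $Z\mu(E)\ge e^{-C\sqrt A K}$. We can thus fix $A$, independently of $n$, so that

$$
\mu(E)\ge e^{-AK},\qquad \mu(G^c)\le e^{-2K}\mu(E). \tag{A4}
$$

Start the process from $\mu(\cdot\,|E)$. Its law is that of the stationary process conditioned on $\eta_0\in E$.

The total jump rate is at most $2\ell$. The stationary process therefore visits $G^c$ before time $T+1$ with probability at most $[1+2\ell(T+1)]\mu(G^c)$. By (A4), our process stays in $G$ except with probability $e^{-K}$. On $E\cap G$, condition 1 gives

$$
\max|\zeta_0-q|\le C\sqrt{A/n}\,D. \tag{A5}
$$

### 3. Elimination of the random field

Let $\Delta$ be the discrete Laplacian with zero boundary values at $\pm\ell$. Define

$$
\psi_t=e^{(T-t)\Delta/2}\psi_T,\qquad \psi_T(x)=\frac{(w-|x|)_+}{w^2},\qquad \Gamma_t(\eta)=\sum_x\psi_t(x)\zeta(x).
$$

The heat semigroup is a contraction in the maximum and sum norms, and it commutes with $\Delta$. Hence

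$$
0\le\psi_t\le1/w,\qquad \max|\nabla\psi_t|\le\sum_x|\Delta\psi_t|\le4/w^2 .
$$

The mass $\Psi_t=\sum_x\psi_t(x)$ is a survival probability of a rate-one random walk started within $\ell/2$ of the origin. Kolmogorov's inequality gives $1-4\tau\le\Psi_t\le1$.

Let $r(\eta,\eta')$ and $\mathcal L$ be the jump rates and generator of the path. Let $r_0$ and $\mathcal L_0$ be those for $\xi=0$. Then

$$
\mathcal L_0\zeta(x)=\tfrac12\Delta\zeta(x)+\tanh(h_0/N)\,I_x .
$$

For paths that differ by one flip, put

$$
a(\eta,\eta')=e^{-W(\eta)}\,\frac{r_0(\eta,\eta')}{r(\eta,\eta')}.
$$

Both $\mu r$ and $\mu e^{-W}r_0$ are symmetric by detailed balance, so $a$ is symmetric. It equals $1+O(R+\delta)$ if either path lies in $G$. The function

$$
\omega_t(\eta,\eta')=[1-a(\eta,\eta')]\,[\Gamma_t(\eta')-\Gamma_t(\eta)]\;\mathbf 1\{\eta\in G\text{ or }\eta'\in G\}
$$

is therefore antisymmetric and of size $O((R+\delta)/\ell)$. For $\eta\in G$,

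$$
\operatorname{div}\omega_t(\eta):=\sum_{\eta'}r(\eta,\eta')\,\omega_t(\eta,\eta')=\mathcal L\Gamma_t-e^{-W}\mathcal L_0\Gamma_t .
$$

On the event that the path stays in $G$, Dynkin's formula becomes

$$
\begin{aligned}
\Gamma_T(\eta_T)-\Gamma_0(\eta_0)={}&\int_0^T(\partial_t+\mathcal L_0)\Gamma_t\,dt+\int_0^T(e^{-W}-1)\,\mathcal L_0\Gamma_t\,dt\\
&+\int_0^T\operatorname{div}\omega_t\,dt+\mathcal M_T ,
\end{aligned}\tag{A6}
$$

where $\mathcal M$ is a martingale and the integrands are evaluated at $\eta_t$. We show that the last three terms are negligible compared with $D$.

On $G$, summation by parts gives $\mathcal L_0\Gamma_t=O(D/\ell^2+1/N)=O(1/N)$. The second term is therefore $O(RD)=o(D)$.

Every path has at most $2\chi\ell$ corners. So $\mathcal M$ has jumps $O(1/\ell)$ and $Q=O(\chi\ell)=O(D^2/K)$. For any fixed $\epsilon>0$, Eq. (6) gives $|\mathcal M_T|\le\epsilon D$ except with probability $e^{-c'K}$, for some $c'>0$.

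For the third term we use the forward–backward decomposition of Lyons and Zheng [19]. Under the stationary law, the sum of $\omega_t$ over the jumps in $[0,T]$ equals $\int\operatorname{div}\omega_t\,dt$ plus a martingale. The same holds for the time-reversed process, which has the same law. By antisymmetry, the two sums over jumps cancel. Thus $-2\int\operatorname{div}\omega_t\,dt$ is the sum of the terminal values of two martingales.

These martingales have jumps $O((R+\delta)/\ell)$ and $Q=O((R+\delta)^2D^2/K)$. By (6), the integral exceeds $\epsilon D$ in absolute value with stationary probability at most $4\exp[-c'K/(R+\delta)]$. Since $R+\delta\to0$, this is still below $e^{-K}$ after division by $\mu(E)\ge e^{-AK}$.

### 4. The velocity

By the choice of $\psi_t$,

$$
(\partial_t+\mathcal L_0)\Gamma_t=\tanh(h_0/N)\sum_x\psi_t(x)I_x .
$$

Condition 2 and summation by parts show that the sum equals $\chi\Psi_t/2+O(D/\ell)$. The first term in (A6) is therefore

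$$
\frac{h_0\chi}{2N}\int_0^T\Psi_t\,dt+o(D).
$$

Since $\Delta q=c/N$,

$$
\sum_x\psi_0(x)q(x)=\sum_x\psi_T(x)q(x)+\frac c{2N}\int_0^T\Psi_t\,dt .
$$

By (A5) and condition 1, each of the following replacements costs at most $C\sqrt{A/n}\,D$: $\Gamma_0(\eta_0)$ by $\sum\psi_0q$, $\Gamma_T(\eta_T)$ by $\zeta_T(0)$, and $\sum\psi_Tq$ by $q(0)$. Equation (A6) thus gives

$$
\Big|\zeta_T(0)-q(0)-\frac fN\int_0^T\Psi_t\,dt\Big|\le\big(C\sqrt{A/n}+2\epsilon+o(1)\big)D .
$$

The integral term differs from $\tau fD$ by at most $4\tau^2|f|D$. During $[T,T+1]$, column $0$ jumps at most $K=o(D)$ times, except with probability $e^{-K}$.

Take $n$ large and $\epsilon$ small. The exceptional probabilities add up to less than $L^{-10}$, because $K/\log L\to\infty$. This proves Lemma 1. ∎

## Appendix B: Interface pinned by a band of impurities

We prove the confinement stated in Theorem 2. Write $\Lambda=\log L$ and $d=\lceil k\Lambda^2\rceil$. Then $k\to\infty$, $k^3\sim N/\Lambda$ and $\delta k^{3/2}\sim\Lambda^{3/2}$. In this appendix, $c$ and $C$ are positive constants independent of $L$.

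Take a range of $O(L)$ columns that contains the bounding rectangle of the grain. Consider a path on this range with both ends fixed at height $k$, and suppress all flips that would take it outside $0\le\eta\le d$. Start it from its reversible measure $\mu$.

By monotonicity, the grain stays below this path as long as the ceiling has suppressed no flip. That is guaranteed until the path first reaches height $d-1$. We show that, except for impurity configurations of probability at most $L^Ce^{-c\Lambda^{5/4}}$,

$$
\mu(\max\eta\ge d-1)\le e^{-c\Lambda^{11/4}}. \tag{B1}
$$

Stationarity then bounds the probability of reaching $d-1$ before time $e^{\Lambda^2}$ by $CLe^{\Lambda^2-c\Lambda^{11/4}}$. Theorem 2 follows by the Borel–Cantelli lemma.

A path that reaches $d-1$ does so during an excursion above height $k$, on some interval $[x_-,x_+]$. Put $n=x_+-x_-$ and $m=\lfloor n/3k^2\rfloor$. Condition on the path outside this interval, with $\eta(x_\pm)=k$. A path on the interval has weight

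$$
2^{-n}\exp\Big[\frac hN\sum_x(\eta(x)-k)-2\sum_{z\text{ above }\eta}\xi_z\Big].
$$

Let $Z$ be the total weight. Let $Z_{\rm ex}$ be the weight of the excursions above $k$ that reach $d-1$. The conditional probability of such an excursion is $Z_{\rm ex}/Z$.

These excursions do not enter the band. The Gaussian bound on the maximum of a simple random walk gives

$$
\log Z_{\rm ex}\le-\frac{d^2}{8n}+\frac{hnd}N\le-\frac{c\Lambda^4}{m+1}+C(m+1)\Lambda . \tag{B2}
$$

To bound $Z$ from below, cut the interval into $m$ segments of length $3k^2$ and a remainder. Require $\eta=k$ at the cuts, and keep the path in $[k,2k]$ on the remainder. On each segment, consider two families of paths.

- Paths of the first family stay in $[k,2k]$.
- Paths of the second family stay in $[0,k]$. They are at height $k/2$ at both ends of the middle third, and they stay in $[0,k/2]$ on that third.

Each leg confines a walk to a strip of width of order $k$, for $O(k^2)$ steps, with a prescribed endpoint. By the gambler's ruin estimate and the local limit theorem, each family has random-walk probability at least $k^{-C}$. The same holds for the remainder. The uniform field reduces the total weight by at most a factor $e^{-hnk/N}\ge e^{-C(m+1)}$.

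The impurity factor is $1$ for the first family. For the second family on segment $i$, Jensen's inequality bounds its average below by $e^{X_i}$, where

$$
X_i=-2\sum_z\rho_z\xi_z
$$

and $\rho_z$ is the fraction of paths in the family that pass below $z$.

The $X_i$ are independent weighted sums of fair signs. At least $k^3/8$ band sites in each segment have $\rho_z=1$, so the variance of $X_i$ is at least $c\Lambda^3$. The Paley–Zygmund inequality and symmetry give $\mathbb P(X_i\ge c\Lambda^{3/2})\ge3/32$. Hence

$$
\sum_i\max(X_i,0)\ge c\,m\Lambda^{3/2}
$$

except with probability $e^{-cm}$. We impose this on all $O(L^2)$ intervals with $m\ge\Lambda^{5/4}$.

Choosing the better family on each segment gives

$$
\log Z\ge-C(m+1)\Lambda+c\,m\Lambda^{3/2}\,\mathbf 1\{m\ge\Lambda^{5/4}\}. \tag{B3}
$$

If $m<\Lambda^{5/4}$, the first term of (B2) is at most $-c\Lambda^{11/4}$, while the error terms are $O(\Lambda^{9/4})$. If $m\ge\Lambda^{5/4}$, the gain in (B3) dominates the error terms and is at least $c\Lambda^{11/4}$. In both cases $Z_{\rm ex}/Z\le e^{-c\Lambda^{11/4}}$. Summing over intervals proves (B1). ∎
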